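\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\mathrm D}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Lipb}{\operatorname{Lip}_{\rm bs}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dive}{\operatorname{div}}
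\newcommand{\supp}{\operatorname{supp}}

\title{On the Local-to-Global property of $\RCD(K,N)$ spaces without local compactness and across singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a metric measure space is $\RCD(K,N)$, $N\in[1,\infty]$, if it is locally $\RCD(K,N)$ outside a closed set whose $r$-neighbourhoods have measure $o(r^2)$ on bounded sets and whose complement is a length space. Local compactness, volume growth, doubling and Poincar\'e inequalities are not assumed, and $o(r^2)$ cannot be replaced by $O(r^2)$.

In particular, singular sets of codimension larger than two are removable for lower Ricci bounds. This answers a question of Antonelli and Sz\'ekelyhidi.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{\em Globalization of curvature-dimension conditions.}
On a manifold a lower Ricci bound can be checked point by point. Its synthetic versions, the $\CD(K,N)$ condition of \textsc{Lott--Villani} \cite{LV} and \textsc{Sturm} \cite{St} and the Riemannian refinement $\RCD(K,N)$ \cite{AGSb,G15}, involve the whole space, and it takes a theorem to recover them from local information. For non-branching or essentially non-branching spaces such theorems are found in \cite{St,BS,AGSb,EKS,CM,Li}.

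With no hypothesis on branching, \textsc{Ambrosio, Mondino and Savar\'e} \cite[Theorems~7.2 and~7.8]{AMS16} globalized the Riemannian condition. They consider a locally compact, infinitesimally Hilbertian length space with $\mm(B_r)\le c\,e^{Ar^2}$, covered by open sets whose closures satisfy the condition. Local compactness is a true restriction when $N=\infty$. Their proof uses Lipschitz cutoff functions with bounded Laplacian, and these may fail to exist without it (Remark~\ref{rem:gauss}).

\paragraph{\em The case of spaces with a singular set.}
In many applications the local bound is available only outside a closed set $S$. A flat cone of angle larger than $2\pi$ shows that a set of codimension two need not be removable. \textsc{Honda} \cite{Ho} treated compact almost smooth spaces under a gradient bound on the eigenfunctions. \textsc{Dai, Wang, Wang and Wei} \cite{DWWW} removed isolated singularities and certain unions of submanifolds for $L^\infty$ Riemannian metrics. \textsc{Honda and Sun} \cite[Theorem~1.2]{HS} removed sets with $\mm(S^r)=O(r^4)$, where $S^r$ is the $r$-neighbourhood of $S$. They assume $N<\infty$, the length and Sobolev-to-Lipschitz properties, and uniformly local doubling and Poincar\'e inequalities.

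Recently \textsc{Antonelli and Sz\'ekelyhidi} \cite[Theorem~1.1]{AS} reached Minkowski codimension larger than $3-\frac1{n-1}$ for $L^\infty$ metrics on closed $n$-manifolds, with a further gain depending on the ellipticity constant. They asked whether codimension larger than $2$ is always enough \cite[Question~1.6]{AS}.

\paragraph{\em The main result.}
Let $(X,\sfd)$ be complete and separable, and let $\mm$ have full support and be finite on bounded sets. Let $S\subset X$ be closed, with
\begin{equation}\label{eq:mink}
\mm(B\cap S^r)=o(r^2)\quad\text{as }r\downarrow0,\quad\text{for every ball }B,
\end{equation}
or with zero $q$-capacity for some $q>2$. We prove in Theorem~\ref{thm:main} that, for all $K\in\R$ and $N\in[1,\infty]$,
\[
X\text{ is }\RCD(K,N)\quad\Longleftrightarrow\quad
X\setminus S\text{ is a length space and is locally }\RCD(K,N).
\]
Here ``locally'' means that each point has a neighbourhood isomorphic to an open subset of some $\RCD(K,N)$ space.

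For $S=\emptyset$ this is the theorem of \cite{AMS16} without local compactness, without the growth bound, and without requiring the closures of the neighbourhoods to be $\RCD$ spaces (Corollary~\ref{cor:LTG}). For almost smooth spaces it lowers the codimension in \cite[Theorem~1.2]{HS} from four to the optimal threshold and removes the doubling and Poincar\'e assumptions. It also answers the question of \cite{AS} affirmatively, even for the Hausdorff codimension (Corollary~\ref{cor:Linfty}).

\paragraph{\em Functionals with linear growth and gradient estimates.}
As in \cite{Ho,HS,AS}, the Bochner inequality extends across $S$ once enough solutions of linear equations are known to be Lipschitz. The threshold $3-\frac1{n-1}$ comes from Kato's inequality, which determines the powers of $|\nabla u|$ that are subharmonic when $u$ is harmonic. We avoid it by changing the equation. Given a $1$-Lipschitz function $g$, we minimize
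\[
\int_X\Big(\Phi(|\nabla u|)+\frac\lambda2(u-g)^2\Big)\,d\mm,
\]
where $\Phi(s)=s^2/2$ for $s\le3$ and $\Phi$ is nearly linear for large $s$. By Bernstein's classical computation, $v=|\nabla u|$ is a subsolution of the linearized equation, whose coefficients are now of size $1/v$. This gains a full power of $v$ in the Caccioppoli inequality, which becomes roughly
\[
\int_{\{v>3\}}\zeta^2v^{1+\delta}\,d\mm\le\frac C\delta\int_{\{v>2\}}|\nabla\zeta|^2v^\delta\,d\mm,\qquad 0<\delta<1,
\]
for cutoff functions $\zeta$ vanishing near $S$. Since $\delta$ can be arbitrarily small, any codimension larger than two forces $v\le3$, and a logarithmic variant reaches \eqref{eq:mink}. Once $v\le3$, the minimizer solves the \emph{linear} equation $\lambda u-\Delta u=\lambda g$.

Only Lipschitz cutoff functions occur, which is why local compactness can be dropped. Truncating a functional and removing the truncation by a gradient bound is a familiar device in the calculus of variations. We also borrow the Galerkin approach to quasilinear regularity from \textsc{Schulz--Violo} \cite{SV}, the tightness argument for capacities from \textsc{R\"ockner--Schmuland} \cite{RS}, and the derivation of the volume growth from \textsc{Picerni} \cite{P}. The versions we need are proved below.

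\paragraph{\em Plan of the paper.}
Section~\ref{sec:prel} recalls the calculus on $\RCD$ spaces, and Section~\ref{sec:int} proves an interior inequality for quasilinear equations on them. In Section~\ref{sec:loc} we pass to spaces that are only locally $\RCD$ and construct the cutoff functions. Section~\ref{sec:lip} contains the Lipschitz estimate. The main theorem, its consequences and its sharpness are in Section~\ref{sec:glob}.

\section{Notation, preliminaries and the Bochner inequality}\label{sec:prel}

\paragraph{\em Sobolev calculus.}
In a \emph{metric measure space} $(X,\sfd,\mm)$, the space $(X,\sfd)$ is complete and separable and $\mm$ is a Borel measure with full support, finite on bounded sets. Integrals are taken over $X$ with respect to $\mm$ unless indicated otherwise. We write $\Lipb$ for the Lipschitz functions with bounded support, $\Lip f$ for the Lipschitz constant and $\lip f$ for the slope. A point $x_0$ being fixed, we set
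\[
\rho_R:=\min\big\{1,(2-\sfd(\cdot,x_0)/R)^+\big\}.
\]

For the following facts see \cite{AGSa,G15,GP}. Let $\V=W^{1,2}(X,\sfd,\mm)$ and let $|\nabla f|$ be the minimal weak gradient. It is local, and $|\nabla f|\le\lip f$ for $f\in\Lipb$. A function is \emph{locally Sobolev} in an open set if it agrees near each point with an element of $\V$; its gradient is then defined by locality. The space is \emph{infinitesimally Hilbertian} if $\V$ is a Hilbert space. In this case $\Lipb$ is dense in $\V$ and gradients belong to the Hilbert module $L^2(TX)$. The Laplacian $\Delta$ is selfadjoint in $L^2$, with domain $\dom(\Delta)$, and generates a sub-Markovian semigroup $\sfP_t$.

\begin{definition}[$\RCD(K,N)$ condition]\label{def:RCD}
Let $K\in\R$ and $N\in[1,\infty]$. An infinitesimally Hilbertian metric measure space is $\RCD(K,N)$ if:
\begin{enumerate}[\rm(i)]
\item $\mm(B_r(x_0))\le Ce^{Cr^2}$ for some $C$ and all $r>0$;
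\item (Sobolev-to-Lipschitz property) every $f\in\V$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative;
\item for all $u\in\dom(\Delta)$ with $\Delta u\in\V$ and all nonnegative $\varphi\in\dom(\Delta)$ with $\varphi,\Delta\varphi\in L^\infty$,
\begin{equation}\label{eq:BE}
\frac12\int|\nabla u|^2\Delta\varphi\ge\int\varphi\Big(\nabla u\cdot\nabla\Delta u+K|\nabla u|^2+\frac{(\Delta u)^2}N\Big).
\end{equation}
\end{enumerate}
\end{definition}

This is equivalent to the definition by optimal transport; see \cite{AGSb,AGMR,AGS15} for $N=\infty$ and \cite{EKS,AMS19,CM,Li} for $N<\infty$. In particular $\RCD(K,N)$ and $\RCD^*(K,N)$ coincide. Every $\RCD(K,N)$ space is a length space and is $\RCD(K,\infty)$.

\paragraph{\em The Hessian and the Bochner inequality.}
Until the end of Section~\ref{sec:int} the space is $\RCD(K,N)$. We use the following results of \cite{Sav} and \cite[Theorem~3.3.8, Corollary~3.3.9, Proposition~3.3.22]{G18}. The class
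\[
\Test:=\{u\in\dom(\Delta)\cap L^\infty:\ |\nabla u|\in L^\infty,\ \Delta u\in\V\}
\]
is dense in $\dom(\Delta)$ for the graph norm. The Hessian is a bounded linear map from $\dom(\Delta)$ to the symmetric tensors with Hilbert--Schmidt norm in $L^2$. If $u\in\Test$, then $|\nabla u|^2\in\V$, $\nabla|\nabla u|^2=2\Hess u(\nabla u)$, and
\begin{equation}\label{eq:Hess}
\int\Big(-\frac12\nabla|\nabla u|^2\cdot\nabla\varphi-\varphi\nabla u\cdot\nabla\Delta u\Big)\ge\int\varphi\big(K|\nabla u|^2+|\Hess u|^2\big)
\end{equation}
for all nonnegative $\varphi\in\V\cap L^\infty$. By \eqref{eq:BE} and approximation of $\varphi$, the same holds with $(\Delta u)^2/N$ in place of $|\Hess u|^2$.

Throughout the paper, given $u$, we write
\[
v:=|\nabla u|,\qquad \nu:=\nabla u/v\ \text{ on }\{v>0\},\qquad\nu:=0\ \text{ on }\{v=0\},\qquad v_\nu:=\nu\cdot\nabla v,
\]
and similarly $v_n,\nu_n$ for $u_n$.

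\begin{lemma}\label{lem:Boch}
Let $u\in\dom(\Delta)$. Then $v\in\V$. Let $\varphi=\psi F(v)$, where $\psi\ge0$ is bounded and Lipschitz, and $F\in C^1([0,\infty))$ is nonnegative with $F(s)$ and $sF'(s)$ bounded. Then $v|\nabla\varphi|\in L^2$, $\dive(\varphi\nabla u)=\nabla\varphi\cdot\nabla u+\varphi\Delta u\in L^2$, and
\begin{equation}\label{eq:Boch}
\int\big(-v\nabla v\cdot\nabla\varphi+\Delta u\,\dive(\varphi\nabla u)\big)\ge\int\varphi\,(Kv^2+Q),
\end{equation}
both for $Q=2|\nabla v|^2-v_\nu^2$ and for $Q=(\Delta u)^2/N$.
\end{lemma}

\begin{proof}
Replacing $\psi$ by $\rho_R\psi$ and letting $R\to\infty$ at the end, we may assume $\psi\in\Lipb$. If $u\in\Test$, the chain rule for $(v^2+\sigma^2)^{1/2}-\sigma$, $\sigma\downarrow0$, gives $v\in\V$ and $\nabla v=\Hess u(\nu)$. After an integration by parts, the left-hand sides of \eqref{eq:Hess} and \eqref{eq:Boch} coincide.

In general take $u_n\in\Test$ converging to $u$ in the graph norm. Along a subsequence, $|\nabla(u_n-u)|\to0$ a.e.\ and the $|\Hess u_n|$ are dominated in $L^2$. The $v_n$ are bounded in $\V$ and converge to $v$ in $L^2$, so $v\in\V$. On $\{v>0\}$ we have $\nu_n\to\nu$ a.e., hence $\nabla v_n\to\Hess u(\nu)=\nabla v$ in $L^2$ on this set.

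Put $\varphi_n=\psi F(v_n)$. Since $sF'(s)$ vanishes at $0$, the fields
\[
v_n\nabla\varphi_n=v_nF(v_n)\nabla\psi+\psi\,v_nF'(v_n)\nabla v_n
\]
converge in $L^2$ to $v\nabla\varphi$, which vanishes on $\{v=0\}$. The left-hand side of \eqref{eq:Boch} for $u_n$ equals $\int(\Delta u_n\,\nu_n-\nabla v_n)\cdot v_n\nabla\varphi_n+\varphi_n(\Delta u_n)^2$, so it converges. This proves \eqref{eq:Boch} for $Q=(\Delta u)^2/N$ and for $Q=|\Hess u|^2$. Finally, by the symmetry of the Hessian,
\[
|\Hess u|^2\ge2|\Hess u(\nu)|^2-\Hess u(\nu,\nu)^2=2|\nabla v|^2-v_\nu^2 .
\]
The formula for the divergence follows by testing with $\Lipb$.
\end{proof}

\section{Interior estimates: regularity of $|\nabla u|$ for quasilinear equations}\label{sec:int}

We fix a nonincreasing function $a\in C^1([0,\infty))$ with $a\le1$ and
\begin{equation}\label{eq:a}
b(s):=(sa(s))'\ge\eps>0 .
\end{equation}
Thus $\eps\le b\le a\le1$ and $sa'(s)=b(s)-a(s)$. On any Hilbert space the map $\xi\mapsto a(|\xi|)\xi$ is Lipschitz and strongly monotone with constant $\eps$. Its linearization at $\nabla u$ is the symmetric form
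\[
\bA(\xi,\xi'):=a(v)\,\xi\cdot\xi'+\big(b(v)-a(v)\big)(\nu\cdot\xi)(\nu\cdot\xi'),
\]
which satisfies
\begin{equation}\label{eq:A}
\eps|\xi|^2\le\bA(\xi,\xi)\le a(v)|\xi|^2 .
\end{equation}
Inside integrals, $a$, $a'$ and $b$ are evaluated at $v$.

\begin{lemma}[Quasilinear Bochner inequality]\label{lem:QB}
Let $u\in\dom(\Delta)$ and let $\varphi$ be as in Lemma~\ref{lem:Boch}. Then $f:=\dive(a(v)\nabla u)=a\Delta u+(b-a)v_\nu$ belongs to $L^2$, and
\begin{equation}\label{eq:QB}
\int\Big(\bA\big(\nabla v,\nabla(v\varphi)\big)+Kav^2\varphi\Big)\le\int f\,\dive(\varphi\nabla u).
\end{equation}
\end{lemma}

\begin{proof}
The formula for $f$ is contained in Lemma~\ref{lem:Boch}. That lemma also applies to $a(v)\varphi$, and we compute
\begin{align*}
-v\nabla v\cdot\nabla(a\varphi)&=-va\,\nabla v\cdot\nabla\varphi-(b-a)\varphi|\nabla v|^2,\\
\Delta u\,\dive(a\varphi\nabla u)&=a\Delta u\,\nabla u\cdot\nabla\varphi+\varphi f\Delta u
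=f\dive(\varphi\nabla u)-v(b-a)v_\nu\,\nu\cdot\nabla\varphi .
\end{align*}
Hence \eqref{eq:Boch} with $Q=2|\nabla v|^2-v_\nu^2$ reads
\[
\int f\dive(\varphi\nabla u)\ge\int\Big(v\,\bA(\nabla v,\nabla\varphi)+\varphi\big((a+b)|\nabla v|^2-av_\nu^2\big)+Kav^2\varphi\Big).
\]
It remains to note that $(a+b)|\nabla v|^2-av_\nu^2=\bA(\nabla v,\nabla v)+b(|\nabla v|^2-v_\nu^2)\ge\bA(\nabla v,\nabla v)$.
\end{proof}

The next proof adapts the Galerkin method of \cite{SV}. We use spectral projections, since the spectrum need not be discrete.

\begin{lemma}[Global regularity]\label{lem:Gal}
If $h\in L^2$, the unique weak solution $u\in\V$ of $u-\dive(a(v)\nabla u)=h$ belongs to $\dom(\Delta)$.
\end{lemma}

\begin{proof}
Let $\V_k\subset\dom(\Delta)$ be the range of the spectral projection of $-\Delta$ on $[0,k]$. It is closed in $\V$ and invariant under $\Delta$, and $\bigcup_k\V_k$ is dense in $\V$. By strong monotonicity there is a unique $u_k\in\V_k$ solving the equation against test functions in $\V_k$, and $u_k\to u$ in $\V$.

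Let $f_k=\dive(a(v_k)\nabla u_k)$. Testing with $\Delta u_k\in\V_k$ gives
\[
\int f_k\Delta u_k=\int(u_k-h)\Delta u_k\le C\|\Delta u_k\|_2 ,
\]
with $C$ independent of $k$. From \eqref{eq:QB} with $\varphi=1$, and from the formula for $f_k$, we obtain respectively
\[
\eps\|\nabla v_k\|_2^2\le C\|\Delta u_k\|_2+C,\qquad
\eps\|\Delta u_k\|_2^2\le\big(C+\|\nabla v_k\|_2\big)\|\Delta u_k\|_2 .
\]
Therefore $\Delta u_k$ is bounded in $L^2$, and $u\in\dom(\Delta)$.
\end{proof}

We call $G\in C^1([0,\infty))$ \emph{admissible} if it is nondecreasing, Lipschitz, and of the form $G(s)=cs$, $c\ge0$, near $0$. In the next statement all balls have the same centre.

\begin{proposition}[Interior inequalities]\label{prop:int}
Let $u,f\in\V$ satisfy $\int a(v)\nabla u\cdot\nabla\phi=-\int f\phi$ for all $\phi\in\V$ supported in $B_{4r}$. Then $v$ agrees in $B_{2r}$ with an element of $\V$. For every admissible $G$ and every Lipschitz $\psi\ge0$ supported in $B_{2r}$,
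\begin{equation}\label{eq:sub}
\int\Big(\bA\big(\nabla v,\nabla(\psi G(v))\big)+\psi G(v)\big(\nu\cdot\nabla f+Kav\big)\Big)\le0 .
\end{equation}
If $a\equiv1$, we also have
\begin{equation}\label{eq:subN}
\int\Big(v\nabla v\cdot\nabla\psi+\psi\Big(\nabla u\cdot\nabla f+Kv^2+\frac{f^2}N\Big)\Big)\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $T:=u-\dive(a(v)\nabla u)\in\V'$, and let $\zeta$ be a Lipschitz cutoff function equal to $1$ on $B_{3r}$ and supported in $B_{4r}$. Then $\zeta T=\zeta(u-f)$. Choose $h_n\in L^2$ with $h_n\to T$ in $\V'$. Multiplication by $1-\zeta$ is continuous on $\V'$, so
\[
T_n:=\zeta(u-f)+(1-\zeta)h_n\in L^2,\qquad T_n\to T\ \text{ in }\V'.
\]
Let $u_n$ solve $u_n-\dive(a(v_n)\nabla u_n)=T_n$. Then $u_n\in\dom(\Delta)$ by Lemma~\ref{lem:Gal}, and $u_n\to u$ in $\V$ by strong monotonicity. Moreover
\[
\dive(a(v_n)\nabla u_n)=f_n:=f+u_n-u\quad\text{in }B_{3r},\qquad f_n\to f\ \text{ in }\V.
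\]

Let $\psi\ge0$ be Lipschitz and supported in $B_{3r}$. Apply \eqref{eq:QB} to $u_n$ with $F(s)=G(s)/s$ and integrate by parts on the right. This gives \eqref{eq:sub} for $u_n,f_n$. If $a\equiv1$, then \eqref{eq:Boch} with $F=1$ gives \eqref{eq:subN} for $u_n,f_n$ in the same way.

For $G(s)=s$ and $\psi=\chi^2$, inequality \eqref{eq:sub} and Young's inequality imply
\begin{equation}\label{eq:Cacc}
\eps\int\chi^2|\nabla v|^2\le4\int v^2|\nabla\chi|^2+2\int\chi^2\big(v|\nabla f|+|K|v^2\big).
\end{equation}
We use this for $u_n,f_n$, with $\chi=1$ on $B_{2r}$ and $\chi$ supported in $B_{3r}$. It follows that $\chi v\in\V$ and that $\nabla v_n\rightharpoonup\nabla v$ in $L^2$ on $B_{2r}$.

Along a subsequence $|\nabla(u_n-u)|\to0$ a.e. The corresponding forms $\bA_n$ are then uniformly bounded and converge a.e.\ to $\bA$, because $b(0)=a(0)$. For $\psi$ supported in $B_{2r}$, all terms of \eqref{eq:sub} and \eqref{eq:subN} pass to the limit, except possibly $\int\psi G'(v_n)\bA_n(\nabla v_n,\nabla v_n)$. This term is at least
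\[
\int\psi G'(v_n)\big(2\bA_n(\nabla v_n,\nabla v)-\bA_n(\nabla v,\nabla v)\big),
\]
which converges to $\int\psi G'(v)\bA(\nabla v,\nabla v)$.
\end{proof}

\section{Locally $\RCD$ spaces and their cutoff functions}\label{sec:loc}

From now on $(X,\sfd,\mm)$ is an arbitrary metric measure space.

\subsection{Thin sets}

\begin{definition}[Thin sets]\label{def:thin}
A closed set $S\subset X$ is \emph{thin} if there is $q\in(2,\infty)$ with the following property. For every open ball $B$ there are Lipschitz functions $\eta_n:X\to[0,1]$, each vanishing in a neighbourhood of $S\cap B$, such that $\eta_n\to1$ in $L^2(B)$ and
\begin{equation}\label{eq:thin}
\|\lip\eta_n\|_{L^2(B)}^2\,\log\big(e+\|\lip\eta_n\|_{L^q(B)}\big)\to0 .
\end{equation}
\end{definition}

The empty set is thin, and thin sets are $\mm$-negligible. We write $S^r:=\{\sfd(\cdot,S)\le r\}$.

\begin{lemma}\label{lem:thin}
A closed set $S$ is thin in each of the following cases.
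\begin{enumerate}[\rm(a)]
\item $S$ satisfies \eqref{eq:mink}.
\item $S$ has zero $q$-capacity for some $q\in(2,\infty)$: for every ball $B$, the infimum of $\int_B(h^q+(\lip h)^q)$ over Lipschitz $h:X\to[0,1]$ equal to $1$ near $S\cap B$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b) take $\eta_n=1-h_n$ for a minimizing sequence $h_n$. In case (a), for $r<1/2$, let $\eta$ be the truncation to $[0,1]$ of $\log(\sfd(\cdot,S)/r^2)/\log(1/r)$. It vanishes on $S^{r^2}$ and equals $1$ outside $S^r$. Put $\omega(r):=\sup_{s\le r}s^{-2}\mm(B\cap S^s)$. The region $\{r^2\le\sfd(\cdot,S)\le r\}$ splits into $O(\log(1/r))$ dyadic shells, and each contributes at most $4\omega(r)/\log^2(1/r)$ to $\int_B(\lip\eta)^2$. Since $\lip\eta\le Cr^{-2}$, the product in \eqref{eq:thin} is at most $C\omega(r)$ for any fixed $q$, and $\omega(r)\to0$.
\end{proof}

\subsection{Localization of the calculus}

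\begin{definition}[Local $\RCD(K,N)$ condition]
An open set $\Omega\subset X$ is \emph{locally $\RCD(K,N)$} if each of its points has an open neighbourhood admitting a measure preserving isometry onto an open subset of an $\RCD(K,N)$ space.
\end{definition}

We say that $\Omega$ is a \emph{length space} if $\sfd(x,y)$ is the infimum of the lengths of the curves joining $x$ to $y$ in $\Omega$, for all $x,y\in\Omega$. In the rest of this section we assume that
\begin{equation}\label{eq:H}
S\text{ is thin and }\Omega:=X\setminus S\text{ is locally }\RCD(K,N).
\end{equation}

For $x\in\Omega$ fix $r_x>0$ such that $B_{6r_x}(x)\subset\Omega$ is identified with a ball of the same radius in an $\RCD(K,N)$ space $Y_x$. A function supported in $B_{5r_x}(x)$ is Sobolev on $X$ if and only if it is Sobolev on $Y_x$, with the same minimal weak gradient. Indeed, after multiplication by a cutoff function, approximating Lipschitz functions can be moved from one space to the other; compare \cite[Theorem~4.19]{AGSb}. The parallelogram identity for weak gradients therefore holds a.e.\ in $\Omega$. Since $\mm(S)=0$, \emph{$X$ is infinitesimally Hilbertian}.

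Let $\cC$ be the class of bounded Lipschitz functions whose support is covered by finitely many balls $B_{r_x}(x)$, $x\in\Omega$.

\begin{lemma}\label{lem:patch}
Let $a$ be as in Section~\ref{sec:int}, and let $u,f\in\V$ satisfy $\dive(a(v)\nabla u)=f$ weakly on $X$. Then $v$ is locally Sobolev in $\Omega$, and $\chi v\in\V$ and \eqref{eq:Cacc} hold for all $\chi\in\cC$. Inequality \eqref{eq:sub}, and \eqref{eq:subN} if $a\equiv1$, hold for all nonnegative $\psi\in\cC$.
\end{lemma}

\begin{proof}
Multiply $u$ and $f$ by a cutoff function equal to $1$ on $B_{4r_x}(x)$ and supported in $B_{5r_x}(x)$, and apply Proposition~\ref{prop:int} in $Y_x$. A function in $\cC$ is a finite sum of Lipschitz functions supported in balls $B_{2r_x}(x)$, which are nonnegative if the function is. Both \eqref{eq:sub} and \eqref{eq:subN} are linear in $\psi$, and \eqref{eq:Cacc} follows from \eqref{eq:sub} as before.
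\end{proof}

\begin{lemma}[Sobolev-to-Lipschitz property]\label{lem:SL}
Assume that $\Omega$ is a length space. If $f$ is locally Sobolev in $\Omega$ and $|\nabla f|\le L$ a.e., then $f$ has an $L$-Lipschitz representative on $X$.
\end{lemma}

\begin{proof}
We may take $L=1$. Let $x\in\Omega$, and let $r<r_x$ be so small that $f$ agrees on $B_{3r}(x)$ with an element of $\V$. For rational $c$, the function $\min\{(f-c)^+,(2r-\sfd(\cdot,x))^+\}$ is Sobolev on $Y_x$ with gradient at most $1$, so it has a $1$-Lipschitz representative. Hence, for $y,z\in B_{r/2}(x)$ outside a null set independent of $c$,
\[
\min\{(f(y)-c)^+,r\}-\min\{(f(z)-c)^+,r\}\le\sfd(y,z)<r .
\]
Letting $c\to f(z)$ gives $f(y)-f(z)\le\sfd(y,z)$. Thus $f$ has a locally $1$-Lipschitz representative in $\Omega$. It is $1$-Lipschitz by the length property, and it extends to $X$ because $\Omega$ is dense.
\end{proof}

\subsection{Cutoff functions without local compactness}

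The following lemma replaces the exhaustion by compact sets. It is a weighted and finite version of the tightness argument of \cite{RS}.

\begin{lemma}\label{lem:tight}
Let $W\in L^1$ be nonnegative, and let $\zeta\in\Lipb$ take values in $[0,1]$, with $\supp\zeta\subset\Omega$. Then there are $\zeta_n\in\cC$ with values in $[0,1]$ such that $\zeta_n\to\zeta$ a.e.\ and $\int W|\nabla(\zeta_n-\zeta)|^2\to0$.
\end{lemma}

\begin{proof}
Enlarging $W$, we may assume $W>0$. Put $\|w\|_W^2:=\int W(w^2+|\nabla w|^2)$. Let $(x_i)$ be dense in $X$ and let
\[
w_k:=\min\{1,\sfd(\cdot,x_1),\dots,\sfd(\cdot,x_k)\}.
\]
These functions are $1$-Lipschitz and decrease to $0$, so $\rho_Rw_k\rightharpoonup0$ in $\V$ for every $R$. The fields $\sqrt W\nabla w_k$ are bounded in $L^2(TX)$. They converge weakly to $0$, as one sees by testing with fields concentrated on a bounded set where $W$ is bounded. By Mazur's lemma there are finite convex combinations $\bar w_j$ of the $w_k$ with $\|\bar w_j\|_W\le4^{-j}$, $j\ge1$. Each $\bar w_j$ dominates some $w_k$, so the closed set $C_j:=\{\bar w_j\le2^{-j}\}$ lies within distance $2^{-j}$ of a finite set.

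Fix $n$ and let $D_l:=C_n\cap\dots\cap C_l$. The set $D:=\bigcap_lD_l$ is closed and totally bounded, hence compact. It is therefore contained in the union $U$ of $X\setminus\supp\zeta$ and finitely many balls $B_{r_x}(x)$. We claim that $D_l\subset U$ for some $l$. Otherwise choose $y_l\in D_l\setminus U$. This sequence is totally bounded, so by completeness it has a cluster point, which lies in $D\setminus U=\emptyset$.

For such an $l$ set $\chi_n:=(1-\sum_{j=n}^l2^j\bar w_j)^+$. This function is Lipschitz and supported in $D_l$, so $\zeta_n:=\zeta\chi_n\in\cC$. Since $\|1-\chi_n\|_W\le2^{1-n}$, the conclusion follows.
\end{proof}

\begin{remark}[Cutoff functions with bounded Laplacian]\label{rem:gauss}\upshape
Consider a separable Hilbert space of infinite dimension with a nondegenerate centred Gaussian measure, a standard example of an $\RCD(0,\infty)$ space. Let $e_k$ be unit eigenvectors of the covariance, with eigenvalues $\kappa_k\to0$. If $\chi$ is Lipschitz and $\Delta\chi\in L^\infty$, then $|\sfP_t\chi-\chi|\le t\|\Delta\chi\|_\infty$ everywhere. Mehler's formula gives $|\sfP_t\chi(Re_k)-\sfP_t\chi(0)|\le Re^{-t/\kappa_k}\Lip\chi$. Hence $\chi(Re_k)\to\chi(0)$ for every $R>0$, and $\chi$ cannot be a cutoff function around $0$ with bounded support.
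\end{remark}

\section{The Lipschitz estimate for the resolvent}\label{sec:lip}

\begin{theorem}\label{thm:lip}
Assume \eqref{eq:H} and that $\Omega$ is a length space. If $\lambda\ge2|K|+2$ and $g\in\Lipb$, then $\lambda(\lambda-\Delta)^{-1}g$ has a representative with Lipschitz constant at most $4\Lip g$.
\end{theorem}

\begin{proof}
By linearity we may assume $\Lip g\le1$. Put $E:=\frac12\int|\nabla g|^2$.

\emph{Step 1: the modified problem.}
Fix a continuous nonincreasing function $b_0$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. For $\eps\in(0,1)$ let
\[
a_\eps(s):=\frac1s\int_0^s\big(\eps+(1-\eps)b_0(t)\big)\,dt,\qquad\Phi_\eps(s):=\int_0^st\,a_\eps(t)\,dt .
\]
The coefficient $a_\eps$ satisfies the assumptions of Section~\ref{sec:int}, and
\begin{equation}\label{eq:aeps}
a_\eps=1\ \text{ on }[0,3],\qquad s\,a_\eps(s)\le4+\eps s .
\end{equation}
Moreover $\eps s^2/2\le\Phi_\eps(s)\le s^2/2$, and $\Phi_\eps(s)\ge s$ for $s\ge2$. Since $\Phi_\eps''\le1$, we also have $(\Phi_\eps')^2\le2\Phi_\eps$.

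Let $u_\eps\in\V$ minimize $\int\big(\Phi_\eps(|\nabla u|)+\frac\lambda2(u-g)^2\big)$, and put $v_\eps:=|\nabla u_\eps|$ and $Z_\eps:=a_\eps(v_\eps)\nabla u_\eps$. Then
\begin{equation}\label{eq:EL}
\dive Z_\eps=\lambda(u_\eps-g)\in\V .
\end{equation}
Comparison with the competitor $g$ gives
\begin{equation}\label{eq:en}
\int_{\{v_\eps>2\}}v_\eps\le E,\qquad\eps\int v_\eps^2\le2E,\qquad\int|Z_\eps|^2\le2E,\qquad\lambda\int(u_\eps-g)^2\le2E .
\end{equation}

\emph{Step 2: a weighted Caccioppoli inequality.}
Let $H\in C^1([2,\infty))$ be positive, with $1/H$ Lipschitz and $H'(s)\le-cs^{-2}$ for some $c>0$. We claim that
\begin{equation}\label{eq:key}
\int_{\{v_\eps>3\}}\zeta^2\frac{v_\eps}{H(v_\eps)}\le\int_{\{v_\eps>2\}}|\nabla\zeta|^2\,\frac{4+\eps v_\eps}{v_\eps|H'(v_\eps)|}
\end{equation}
for every $\zeta\in\Lipb$ with values in $[0,1]$ and support in $\Omega$.

The weight on the right is at most $C(v_\eps+v_\eps^2)$ on $\{v_\eps>2\}$, so it is integrable. By Lemma~\ref{lem:tight} and Fatou's lemma we may therefore assume $\zeta\in\cC$. Take a nondecreasing $\beta\in C^1$ equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. The function $G:=\beta/H$, extended by $0$ on $[0,2]$, is admissible. Where $G>0$ we have $G'\ge\beta|H'|/H^2$, and so $G^2/G'\le1/|H'|$.

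We apply \eqref{eq:sub}, through Lemma~\ref{lem:patch}, with $\psi=\zeta^2$ and $f=\lambda(u_\eps-g)$. Dropping the index $\eps$, on $\{v>2\}$ we have
\[
\nu\cdot\nabla f+Kav\ge\lambda(v-1)-|K|v\ge v .
\]
By Young's inequality and \eqref{eq:A},
\[
\bA\big(\nabla v,\nabla(\zeta^2G(v))\big)=\zeta^2G'(v)\,\bA(\nabla v,\nabla v)+2\zeta G(v)\,\bA(\nabla v,\nabla\zeta)\ge-\frac{a(v)}{|H'(v)|}|\nabla\zeta|^2
\]
on $\{v>2\}$, while the left-hand side vanishes elsewhere. Together with \eqref{eq:aeps} this proves \eqref{eq:key}.

The choice $H(s)=1/s$ and \eqref{eq:en} give a bound independent of $\eps$:
\begin{equation}\label{eq:L2}
\int\zeta^2v_\eps^2\le9\int\zeta^2+6E(\Lip\zeta)^2 .
\end{equation}

\emph{Step 3: for every $R_0>0$,}
\begin{equation}\label{eq:meas}
\lim_{\eps\downarrow0}\mm\big(B_{R_0}(x_0)\cap\{v_\eps>3\}\big)=0 .
\end{equation}
Let $q$ be as in Definition~\ref{def:thin} and let $\delta:=1-2/q\in(0,1)$. For $\tau\ge1$ put
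\[
M:=\log(1+\tau),\qquad H(s):=s^{-\delta}+\frac1M\log(1+\tau s^{-\delta}).
\]
On $[2,\infty)$ we have $s^{-\delta}\le H\le2$ and
\[
-sH'(s)=\delta\Big(s^{-\delta}+\frac1{M(1+s^\delta/\tau)}\Big).
\]
Thus $H$ is allowed in Step~2, and \eqref{eq:key} yields
\begin{equation}\label{eq:key2}
\int_{\{v_\eps>3\}}\zeta^2\le\frac1\delta\int_{\{v_\eps>2\}}|\nabla\zeta|^2(4+\eps v_\eps)\min\Big\{v_\eps^\delta,\ M\Big(1+\frac{v_\eps^\delta}\tau\Big)\Big\}.
\end{equation}
For fixed $\zeta$, the part containing the factor $\eps v_\eps$ tends to $0$ with $\eps$. Indeed, by H\"older's inequality and \eqref{eq:en},
\[
\eps\int_{\{v_\eps>2\}}v_\eps^{1+\delta}\le\eps\,(2E/\eps)^{(1+\delta)/2}E^{(1-\delta)/2}.
\]

Let $R\ge R_0$, let $\eta_n$ be given by Definition~\ref{def:thin} for $B=B_{3R}(x_0)$, and set
\[
\alpha_n:=\|\lip\eta_n\|^2_{L^2(B)},\qquad\gamma_n:=e+\|\lip\eta_n\|_{L^q(B)} .
\]
The function $\zeta=\rho_R\eta_n$ is supported in $\Omega$, and $|\nabla\zeta|^2\le2R^{-2}+2(\lip\eta_n)^2\mathbf 1_B$. In \eqref{eq:key2} we pair the first of these two terms with the first entry of the minimum, and the second term with the second entry. By \eqref{eq:en} and H\"older's inequality,
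\[
\int_{\{v_\eps>2\}}v_\eps^\delta\le E,\qquad\int_{B\cap\{v_\eps>2\}}(\lip\eta_n)^2v_\eps^\delta\le\gamma_n^2E^\delta .
\]
Since $1\le2\eta_n^2+2(1-\eta_n)^2$ and $\rho_R=1$ on $B_{R_0}(x_0)$, we obtain
\[
\limsup_{\eps\downarrow0}\mm\big(B_{R_0}(x_0)\cap\{v_\eps>3\}\big)\le\frac{16}\delta\Big(\frac E{R^2}+M\alpha_n+\frac M\tau\gamma_n^2E^\delta\Big)+2\int_B(1-\eta_n)^2 .
\]
Choose $\tau=R^2\gamma_n^4$, with $R\ge1$. As $M\le\sqrt\tau$, we have $M\gamma_n^2/\tau\le1/R$. As $M\le\log(2R^2)+4\log\gamma_n$, condition \eqref{eq:thin} gives $M\alpha_n\to0$ when $n\to\infty$. Letting $n\to\infty$ and then $R\to\infty$ proves \eqref{eq:meas}.

\emph{Step 4: return to the linear equation.}
By \eqref{eq:en}, along a sequence $\eps\downarrow0$ we have $u_\eps\rightharpoonup u$ in $L^2$ and $Z_\eps\rightharpoonup Z$ in $L^2(TX)$. By \eqref{eq:EL}, $\dive Z=\lambda(u-g)$ on the whole of $X$. Since $|Z_\eps|\le4+\eps v_\eps$ and $\eps v_\eps\to0$ in $L^2$, we have $|Z|\le4$.

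By \eqref{eq:L2}, $u$ is locally Sobolev in $\Omega$ and $\nabla u_\eps\rightharpoonup\nabla u$ in $L^2$ on each ball $B_{r_x}(x)$. On such a ball $\nabla u_\eps-Z_\eps$ is bounded in $L^2$ and vanishes outside $\{v_\eps>3\}$, so it converges weakly to $0$ by \eqref{eq:meas}. Hence $\nabla u=Z$ a.e., and Lemma~\ref{lem:SL} shows that $u$ has a $4$-Lipschitz representative. Since $u$ and $|\nabla u|$ are in $L^2$, the functions $\rho_Ru$, $R\ge1$, are bounded in $\V$, and so $u\in\V$. Therefore $\Delta u=\lambda(u-g)$, that is, $u=\lambda(\lambda-\Delta)^{-1}g$.
\end{proof}

\section{Globalization of the $\RCD(K,N)$ condition}\label{sec:glob}

\subsection{The Bochner inequality and the volume growth}

In this subsection we assume \eqref{eq:H} and that $\Omega$ is a length space. With Theorem~\ref{thm:lip} at hand, we can cross $S$ by a capacity argument, as in \cite{Ho}.

\begin{proposition}\label{prop:BE}
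The space $X$ satisfies condition {\rm(iii)} of Definition~\ref{def:RCD}. Moreover
\begin{equation}\label{eq:grad}
|\nabla\sfP_tg|\le e^{-Kt}\,\sfP_t|\nabla g|\qquad\text{for all }g\in\V,\ t>0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda\ge2|K|+2$, $g\in\Lipb$ and $u=\lambda(\lambda-\Delta)^{-1}g$. Then $f:=\Delta u=\lambda(u-g)\in\V\cap L^\infty$, and $v\in L^2\cap L^\infty$ by Theorem~\ref{thm:lip}. With $\eta_n$ and $\alpha_n$ as in Step~3 above,
\[
\int v^2|\nabla(\rho_R\eta_n)|^2\le2R^{-2}\|v\|_2^2+2\|v\|_\infty^2\alpha_n .
\]
Lemma~\ref{lem:tight} with $W=v^2$ and a diagonal argument thus provide $\zeta_n\in\cC$ with
\[
0\le\zeta_n\le1,\qquad\zeta_n\to1\ \text{ a.e.},\qquad\|v\nabla\zeta_n\|_2\to0 .
\]
We apply Lemma~\ref{lem:patch} with $a\equiv1$. By \eqref{eq:Cacc} the functions $\zeta_nv$ are bounded in $\V$, so $v\in\V$. Given a nonnegative $\psi\in\Lipb$, use $\psi\zeta_n$ in \eqref{eq:sub} and \eqref{eq:subN}. The terms containing $\nabla\zeta_n$ are bounded by $C\|\nabla v\|_2\|v\nabla\zeta_n\|_2$, so both inequalities hold for $\psi$.

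Since $v$ and $f$ are bounded, \eqref{eq:subN} extends by density to all nonnegative $\psi\in\V$. As $v^2\in\V$, an integration by parts gives \eqref{eq:BE} for $u$. Now let $u$ be any function in $\dom(\Delta)$ with $\Delta u\in\V$. Choose $g_n\in\Lipb$ converging to $u-\Delta u/\lambda$ in $\V$, and put $u_n=\lambda(\lambda-\Delta)^{-1}g_n$. Then $u_n\to u$ and $\Delta u_n\to\Delta u$ in $\V$, so \eqref{eq:BE} passes to the limit.

To prove \eqref{eq:grad}, return to $g\in\Lipb$. In \eqref{eq:sub} drop the nonnegative term containing $G'$, and let $G$ tend to $\mathbf 1_{(0,\infty)}$ with $0\le G\le1$. We get
\[
\int\big(\nabla v\cdot\nabla\psi+(\lambda+K)v\psi\big)\le\lambda\int|\nabla g|\psi
\]
for nonnegative $\psi\in\Lipb$, and by density for nonnegative $\psi\in\V$. Since resolvents preserve positivity,
\[
\big|\nabla\lambda(\lambda-\Delta)^{-1}g\big|\le\lambda(\lambda+K-\Delta)^{-1}|\nabla g| .
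\]
This extends to all $g\in\V$. Iterating $n$ times with $\lambda=n/t$ and letting $n\to\infty$ gives \eqref{eq:grad}.
\end{proof}

The fact that condition (i) of Definition~\ref{def:RCD} follows from the other conditions is due to \cite{P}. With \eqref{eq:grad} available the argument is short, and we include it.

\begin{lemma}\label{lem:growth}
The space $X$ satisfies condition {\rm(i)} of Definition~\ref{def:RCD}.
\end{lemma}

\begin{proof}
Fix a nonzero $g\in\Lipb$ with $0\le g\le1/2$, and let $g_t=\sfP_tg$. For $\sigma\in(0,1/4)$ put $\Psi(s)=(s+\sigma)\log(s+\sigma)-\sigma\log\sigma$ and $w=g_1+\sigma$. Differentiating $s\mapsto\int\Psi(g_{1-s})\sfP_s\phi$ for $\phi\in L^1\cap L^\infty$, we find
\[
\sfP_1\Psi(g)-\Psi(g_1)=\int_0^1\sfP_s\Big(\frac{|\nabla g_{1-s}|^2}{g_{1-s}+\sigma}\Big)\,ds .
\]
The left-hand side is at most $w\log(1/w)$, because $\Psi(g)\le-\sigma\log\sigma$ and $\sfP_1$ is sub-Markovian. By the Cauchy--Schwarz inequality and \eqref{eq:grad}, the integrand is at least
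\[
(\sfP_s|\nabla g_{1-s}|)^2/w\ge e^{-2|K|}|\nabla w|^2/w .
\]
Hence $|\nabla\sqrt{\log(1/w)}|\le e^{|K|}$, and $\sqrt{\log(1/w)}$ is $e^{|K|}$-Lipschitz by Lemma~\ref{lem:SL}. Since $\sfP_1$ is injective, $g_1>0$ on a set of positive measure. Letting $\sigma\downarrow0$ along a sequence, we obtain a constant $C_0$ with
\[
g_1\ge\exp\Big(-\big(C_0+e^{|K|}\sfd(\cdot,x_0)\big)^2\Big)\quad\text{a.e.}
\]
As $g_1\in L^1$, the growth bound follows.
\end{proof}

\subsection{The Local-to-Global theorem}

\begin{theorem}[Local-to-Global across a thin set]\label{thm:main}
Let $(X,\sfd,\mm)$ be a metric measure space, $K\in\R$ and $N\in[1,\infty]$. Let $S\subset X$ be thin, for instance a closed set satisfying \eqref{eq:mink} or having zero $q$-capacity for some $q>2$. Put $\Omega=X\setminus S$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $X$ is an $\RCD(K,N)$ space;
\item $\Omega$ is locally $\RCD(K,N)$ and is a length space;
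\item $\Omega$ is locally $\RCD(K,N)$, and $X$ is a length space with the Sobolev-to-Lipschitz property.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (b). We saw in Section~\ref{sec:loc} that $X$ is infinitesimally Hilbertian. Conditions (i), (ii) and (iii) of Definition~\ref{def:RCD} are given by Lemma~\ref{lem:growth}, Lemma~\ref{lem:SL} and Proposition~\ref{prop:BE}. So (a) holds. The implication from (a) to (c) is immediate.

Assume (c), and let $\sfd_\Omega\ge\sfd$ be the length distance of $\Omega$, possibly infinite. It agrees with $\sfd$ on each ball $B_{r_x}(x)$, because $Y_x$ is a length space. Fix $x\in\Omega$ and $L>0$, and let $f=(L-\sfd_\Omega(x,\cdot))^+$ on $\Omega$ and $f=0$ on $S$. Then $f$ is locally $1$-Lipschitz in $\Omega$ and vanishes outside $B_L(x)$.

Take $\eta_n$ as in Definition~\ref{def:thin} for $B=B_{L+1}(x)$. The function $\eta_nf$ is locally Lipschitz on $X$ with constant $1+L\Lip\eta_n$, hence Lipschitz since $X$ is a length space. By \eqref{eq:thin} these functions are bounded in $\V$, and they converge to $f$ in $L^2$. Therefore $f\in\V$, with $|\nabla f|\le1$. Its $1$-Lipschitz representative coincides with $f$ on $\Omega$ by continuity. For $y\in\Omega$ we get $\min\{L,\sfd_\Omega(x,y)\}=f(x)-f(y)\le\sfd(x,y)$. Letting $L\to\infty$ proves (b).
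\end{proof}

Taking $S=\emptyset$ we obtain the following.

\begin{corollary}[Local-to-Global without local compactness]\label{cor:LTG}
Let $K\in\R$ and $N\in[1,\infty]$. A metric measure space which is a length space and is locally $\RCD(K,N)$ is an $\RCD(K,N)$ space.
\end{corollary}

This contains \cite[Theorems~7.2 and~7.8]{AMS16}, because each set $U_i$ of the covering used there is open in the $\RCD(K,N)$ space $\bar U_i$.

A weighted Riemannian manifold without boundary whose $N$-Bakry--\'Emery tensor is at least $K$ is locally $\RCD(K,N)$, whether or not it is complete. Indeed, its small closed balls are geodesically convex, and hence are $\RCD(K,N)$ spaces \cite{St,Han}. Theorem~\ref{thm:main} thus applies to the metric completion of any connected such manifold, provided that balls have finite measure and the added set is thin. We single out one case.

\begin{corollary}[$L^\infty$ Riemannian metrics]\label{cor:Linfty}
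Let $(M,h)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $S\subset M$ be closed. Assume that $\dim_{\mathcal H}S<n-2$, or that $\mathrm{vol}_h(S^r)=o(r^2)$. Let $g$ be a smooth metric on $M\setminus S$ with $\Lambda^{-1}h\le g\le\Lambda h$ for some $\Lambda\ge1$ and $\mathrm{Ric}_g\ge Kg$. Then the metric completion of $(M\setminus S,g)$, endowed with $\mathrm{vol}_g$, is an $\RCD(K,n)$ space.
\end{corollary}

\begin{proof}
In both cases $\mathcal H^{n-1}(S)=0$. In coordinates, almost every segment parallel to a given one then misses $S$, so the length distance of $(M\setminus S,h)$ is $\sfd_h$. The completion is therefore $M$, with a distance bi-Lipschitz equivalent to $\sfd_h$ and a measure comparable to $\mathrm{vol}_h$. Thinness is invariant under such changes. Condition (b) of Theorem~\ref{thm:main} holds by construction, so it suffices to check that $S$ is thin in $(M,h)$.

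In the second case this is Lemma~\ref{lem:thin}(a). In the first, if $S\ne\emptyset$, choose $q\in(2,n)$ with $\mathcal H^{n-q}(S)=0$. Cover $S$ by finitely many open balls of radii $r_i<1$ with $\sum r_i^{n-q}$ arbitrarily small. Take the maximum of the $r_i^{-1}$-Lipschitz cutoff functions equal to $1$ on these balls and vanishing outside their doubles. It shows that $S$ has zero $q$-capacity, and Lemma~\ref{lem:thin}(b) applies.
\end{proof}

Corollary~\ref{cor:Linfty} answers \cite[Question~1.6]{AS}. As observed after that question, it follows that the removability theorem for four-dimensional $L^\infty$ Einstein metrics \cite[Theorem~1.2]{AS} holds for singular sets of Assouad codimension larger than $2$.

\begin{remark}[Sharpness]\upshape
The standard counterexample shows that $o(r^2)$ cannot be replaced by $O(r^2)$, nor $q>2$ by $q=2$. Let $X$ be the flat cone of total angle $\theta>2\pi$ and let $S$ be its vertex. Then $\mm(S^r)=\theta r^2/2$, $S$ has zero $2$-capacity, and (b) holds with $K=0$ and $N=2$. Take two arcs $I_0,I_1$ of the link at distance larger than $\pi$, and let $\mu_i$ be the normalized area on $[1,1+\sigma]\times I_i$. All geodesics between the two supports pass through the vertex, so any Wasserstein midpoint is concentrated in $S^\sigma$. Its entropy is at least $2\log(1/\sigma)-C$, while that of $\mu_i$ is at most $\log(1/\sigma)+C$. Hence $X$ is not $\CD(K,\infty)$ for any $K$.

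In (b) it is not enough that $X$ be a length space, as two copies of $\R^3$ glued at a point show. We do not know whether $\mathcal H^{n-2}(S)=0$ suffices in Corollary~\ref{cor:Linfty}.
\end{remark}

\end{document}
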